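\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\n{\mathbf n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Clustering in lattice gauge models]{Reflection geometry of Gibbs states, and power law clustering in lattice gauge models at all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every pure phase of Wilson's lattice gauge model on $\Z^d$, $d\ge3$, the truncated correlations of all local observables decay at least as fast as $|x|^{2-d}$. This holds for every compact matrix group and at every coupling, with a constant which depends only on $d$. In particular it covers four dimensional $SU(N)$ lattice Yang--Mills theory at weak coupling. At almost every coupling the correlations of the action density decay at least as fast as $|x|^{-d}$. The proofs use no correlation inequalities and no expansion. They rest on a folding argument, which shows that every periodic Gibbs state has all the symmetries of the lattice and is reflection positive in both the coordinate and the diagonal hyperplanes. The results apply also to gauge--Higgs models and to the Ising, Potts and $O(N)$ spin systems.
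\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two questions have accompanied lattice gauge models since the works of Wegner~\cite{Weg71} and Wilson~\cite{Wil74}. One concerns the expectation values of large Wilson loops. The other concerns the decay of correlations between local observables, cf.~\cite{Cha19}.

For the $\Z_2$ model in three dimensions both can be approached through duality with the Ising model. By that route Aizenman~\cite{Aiz25} completed the proof that the model's deconfinement transition is sharp. In four dimensions, or for a non-abelian group, there is no dual spin system. For non-abelian groups one also lacks the correlation inequalities on which the non-perturbative theory of Ising models is built.

Accordingly, decay of correlations in gauge models has been established mainly in perturbative regimes. Exponential decay is known at strong coupling~\cite{OS78,SZZ23}, and for finite groups also at weak coupling~\cite{AC25}. It cannot hold in general, since the four dimensional $U(1)$ model has a massless phase~\cite{FS82}. For $SU(2)$ in four dimensions we are not aware of any earlier bound on the rate of decay at weak or intermediate coupling.

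One of the themes of~\cite{Aiz25} is the folding of a random current configuration along a hyperplane of symmetry. Here folding is applied to the Gibbs states themselves. In that form it is available for any gauge group, and it yields the following at all couplings.
\begin{enumerate}
\item[(a)] Every periodic Gibbs state is invariant under the full symmetry group of $\Z^d$, and is reflection positive in each of the lattice's mirrors.
\item[(b)] In every pure phase, the correlation coefficient of any two observables of diameter $r$ at distance $|x|$ is at most $C_d\,(r/|x|)^{d-2}$.
\end{enumerate}
We do not prove a mass gap. Nor do we settle the sharpness of deconfinement for $d\ge4$ (cf.~\cite{DS26}), or the existence of the roughening transition which is discussed in~\cite{Aiz25}.

The exponent in (b) is that of the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS76,FILS78}. That bound concerns the two point function of the spin variable of a model with pair interaction. For Ising models it becomes a pointwise estimate~\cite{Sok82} through the inequalities of Schrader and of Messager and Miracle-Sol\'e~\cite{Sch77,MM77}. An infrared bound for Polyakov loops at positive temperature was proved by Borgs and Seiler~\cite{BS83}. The joint use of the spectral representations in the coordinate and the diagonal directions appears in Aizenman and Duminil-Copin~\cite{AD21}. That chessboard estimates constrain all translation invariant Gibbs states, and not only limits of periodic boundary conditions, was observed by Biskup and Koteck\'y~\cite{BK06}.

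The closest relative of (b) is found in relativistic field theory. There Araki, Hepp and Ruelle~\cite{AHR62} derived a cluster bound from locality and the spectrum condition, without assuming a mass gap. Our argument follows that plan. On the lattice neither of the two hypotheses is available at the outset, and substitutes for both are extracted here from the diagonal reflections.

The results are stated in Section~\ref{sec:results}. Statement (a) is proved in Section~\ref{sec:fold}, and (b) in Sections~\ref{sec:cone} and~\ref{sec:cluster}. The faster decay at almost every coupling is derived in Section~\ref{sec:ae}.

\section{The lattice gauge model}\label{sec:model}

\subsection{Variables and Gibbs states}

Let $\G$ be a closed subgroup of $U(N)$. Let $\Phi\subset\C^N$ be a compact $\G$-invariant set, equipped with a $\G$-invariant probability measure of full support. A configuration assigns $U_{xy}=U_{yx}^{-1}\in\G$ to each edge of $\Z^d$, and $\varphi_x\in\Phi$ to each site. The a-priori measure is the product of the Haar measures and of the given measures on $\Phi$. The Hamiltonian is
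\begin{equation}\label{eq:H}
-H=\beta\sum_{p}\re\tr U_p+\kappa\sum_{\{x,y\}}\re\,\big(\varphi_x^*\,U_{xy}\,\varphi_y\big),\qquad \beta,\kappa>0 ,
\end{equation}
where $U_p$ is the ordered product around the plaquette $p$, and the second sum is over the edges.

The choice $\Phi=\{0\}$ gives Wilson's pure gauge model, which for $\G=\{\pm1\}$ is the model of~\cite{Aiz25}. The choice $\G=\{1\}$ gives the nearest neighbor ferromagnets with an arbitrary compactly supported single spin distribution.

Gibbs states are the solutions of the DLR equations for the weight $e^{-H}$. A state is \emph{periodic} if it is invariant under $K\Z^d$ for some integer $K\ge 1$. A \emph{pure phase} is a translation invariant Gibbs state which is ergodic under translations. Pure phases exist at all $\beta,\kappa$, and each translation invariant Gibbs state is a mixture of pure phases~\cite[Ch.~14]{Geo11}.

The gauge transformations are the maps $U_{xy}\mapsto g_xU_{xy}g_y^{-1}$, $\varphi_x\mapsto g_x\varphi_x$. By the DLR equations each Gibbs state is invariant under those of finite support. Hence the expectation of a local function equals that of its gauge average, and it suffices to consider gauge invariant functions.

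By an \emph{observable} we mean a real, continuous, gauge invariant function of finitely many variables. For $B\subset\R^d$, we denote by $\A(B)$ the algebra of observables which depend only on sites and edges contained in $B$. The shift of $F$ by $x$ is denoted $\tau_xF$. In a given state we write
\[
\langle F;G\rangle=\langle FG\rangle-\langle F\rangle\langle G\rangle,\qquad \|F\|_2=\langle F^2\rangle^{1/2}.
\]
For vectors, $|\cdot|$ is the maximum norm. Throughout, $d\ge2$.

\subsection{Mirrors}

A \emph{mirror} is a hyperplane $\{x:\n\cdot x=a\}$ of one of three kinds:
\begin{enumerate}
\item[i)] a \emph{site} mirror, with $\n=\pm e_i$ and $a\in\Z$;
\item[ii)] a \emph{mid-edge} mirror, with $\n=\pm e_i$ and $a\in\Z+\frac12$;
\item[iii)] a \emph{diagonal} mirror, with $\n=\pm e_i\pm e_j$, $i\ne j$, and $a\in\Z$.
\end{enumerate}
The reflection $\theta$ in a mirror is an automorphism of the lattice. It acts on configurations, and thus on observables, by relabeling the sites and the oriented edges.

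\begin{definition}
A state is \emph{reflection positive} in the mirror $\{\n\cdot x=a\}$ if it is invariant under $\theta$, and $\langle F\,\theta F\rangle\ge0$ for all $F\in\A(\{\n\cdot x\ge a\})$.
\end{definition}

\section{The main results}\label{sec:results}

The following statements hold for all $\G$, $\Phi$ and $\beta,\kappa>0$ as above.

\begin{theorem}[Symmetry and positivity]\label{thm:RP}
Every periodic Gibbs state is translation invariant, and is reflection positive in every mirror. In particular it is invariant under all the automorphisms of the lattice $\Z^d$.
\end{theorem}

The assumption of periodicity cannot be dropped, as is shown by the Ising model's Dobrushin states~\cite{Dob72,Bei75,JL26}.

\begin{theorem}[Power law clustering]\label{thm:main}
For each $d\ge3$ there is $C_d<\infty$, depending only on $d$, with the following property. In every pure phase, for all integers $r\ge1$, all $F,G\in\A([-r,r]^d)$ and all $x\in\Z^d\setminus\{0\}$,
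\begin{equation}\label{eq:main}
\big|\langle G;\tau_xF\rangle\big|\ \le\ C_d\Big(\frac r{|x|}\Big)^{d-2}\,\|F\|_2\,\|G\|_2 .
\end{equation}
\end{theorem}

For example, in any pure phase of $SU(N)$ lattice Yang--Mills theory on $\Z^4$, the covariance of two normalized Wilson loops of size $r$ at distance $|x|$ is at most $C\,r^2/|x|^2$, uniformly in $N$ and $\beta$.

Within the class \eqref{eq:H} the exponent cannot be improved. In a magnetized phase of the XY model, Mermin's inequality~\cite{Mer67} bounds the Fourier transform of the transverse correlation from below by a multiple of $|k|^{-2}$.

The uniformity of the constant has the following consequences.

\begin{corollary}\label{cor}
Let $d\ge3$.
\begin{enumerate}
\item[1)] In every periodic Gibbs state $\langle G\,\tau_xF\rangle$ has a limit as $|x|\to\infty$. Its distance from the limit is at most the right side of \eqref{eq:main}.
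\item[2)] If $(\beta_j,\kappa_j)\to(\beta,\kappa)$, then any weak limit of pure phases at $(\beta_j,\kappa_j)$ is a pure phase at $(\beta,\kappa)$.
\end{enumerate}
\end{corollary}

More can be said about the action density
\[
s=2^{2-d}\sum_{p\subset[0,1]^d}\re\tr U_p .
\]
Let $P(\beta)$ be the pressure at a fixed $\kappa$, and set
\[
\chi(\beta)=\liminf_{t\downarrow0}\ t^{-2}\big[P(\beta+t)+P(\beta-t)-2P(\beta)\big].
\]
Since $P$ is convex, $\chi(\beta)$ is finite for Lebesgue almost every $\beta$.

\begin{theorem}\label{thm:ae}
For $d\ge2$, in every periodic Gibbs state and for all $x\ne0$,
\begin{equation}\label{eq:ae}
\big|\langle s;\tau_xs\rangle\big|\le C_d\,\chi(\beta)\,|x|^{-d}.
\end{equation}
\end{theorem}

\section{Folding of Gibbs states}\label{sec:fold}

Reflection positivity is usually inherited from periodic boundary conditions. That gives no direct information on other Gibbs states. Moreover the tori which suit the coordinate mirrors differ from those which suit the diagonal ones. So at the outset it is not even clear that there is a translation invariant Gibbs state with both properties.

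\subsection{Reflection positivity on tori}\label{sec:torus}

Fix a normal $\n$ and let $\ell(x)=\n\cdot x$. For an even $L\ge4$ let $\mathbb T_L$ be the quotient of $\Z^d$ by the lattice generated by $L\n$ and $L(\Z^d\cap\n^\perp)$. We write $\E_L$ for the expectation under the Gibbs measure of $\mathbb T_L$.

On $\mathbb T_L$ the function $\ell$ is defined modulo $L\,(\n\cdot\n)$. The reflection $\theta_a$ in the mirror $\{\ell=a\}$ fixes also, pointwise, the opposite mirror $\{\ell=a+\frac12L\,\n\cdot\n\}$. The two mirrors cut the torus into two closed halves. For any observable $F$ of one half,
\begin{equation}\label{eq:torusRP}
\E_L[F\,\theta_aF]\ge0 .
\end{equation}

This is standard~\cite{FILS78,OS78}, and we recall the reason. Condition on the variables which lie in the two mirrors. It suffices to present the Gibbs factor as
\[
W\,\theta_aW\,\exp\Big(\sum_\alpha B_\alpha\,\theta_aB_\alpha\Big),
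\]
with $W$ and $B_\alpha$ real functions of one half, and then to expand the exponential.

For site mirrors no term of $H$ is cut.

A diagonal mirror cuts only plaquettes which have two opposite corners on it. The corresponding term is $\beta\re\tr[Y(\theta_aY)^*]$, where $Y$ is the product along the plaquette's two edges on one side. It has the required form.

For mid-edge mirrors, the edges which are cut have no sites in common. By gauge invariance their variables may be set to $1$. The terms which are cut then read $\beta\re\tr[U_{xy}(\theta_aU_{xy})^*]$ and $\kappa\re(\varphi_x^*\,\theta_a\varphi_x)$, again of the required form.

\subsection{The folding lemma}

The next statement says that the restriction of a periodic Gibbs state to a slab can be continued by reflections, and that the result is again a Gibbs state.

\begin{lemma}\label{lem:fold}
Let $\mu$ be a periodic Gibbs state. Let $\{\ell=a\}$ be a mirror, $w\ge1$ an integer, and $S=\{a\le\ell\le a+w\}$. Then there is a periodic Gibbs state $\nu$ which agrees with $\mu$ on $\A(S)$ and is reflection positive in $\{\ell=a\}$.
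\end{lemma}

\begin{proof}
Let $\mu$ be invariant under $K\Z^d$, and let $\Gamma=K(\Z^d\cap\n^\perp)$. Denote by $\mathcal K$ the set of Gibbs states which are invariant under $\Gamma$, $\theta_a$ and $\theta_{a+w}$, and are reflection positive in $\{\ell=a\}$. This set is convex and weakly compact. Its elements are periodic, since $\theta_{a+w}\theta_a$ is a non-zero translation in the direction $\n$.

It suffices to show that
\begin{equation}\label{eq:dom}
\text{for each $F\in\A(S)$ there is $\nu\in\mathcal K$ with $\nu(F)\ge\mu(F)$.}
\end{equation}
Indeed, for $F_1,\dots,F_m\in\A(S)$ the set $\{(\nu(F_i))_{i\le m}:\nu\in\mathcal K\}$ is convex and compact. By \eqref{eq:dom}, applied to linear combinations, no hyperplane strictly separates $(\mu(F_i))_{i\le m}$ from this set. So some $\nu\in\mathcal K$ agrees with $\mu$ on $F_1,\dots,F_m$. By compactness some $\nu\in\mathcal K$ agrees with $\mu$ on all of $\A(S)$.

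To prove \eqref{eq:dom}, fix $F$ and let $L$ be a large multiple of $2wK$. The torus $\mathbb T_L$ is the union of the slabs
\[
S_j=\{a+jw\le\ell\le a+(j+1)w\},\qquad j\in\Z/2M\Z,\qquad M=\frac{L\,\n\cdot\n}{2w}.
\]
Let $\Theta_j$ be the element of the group generated by $\theta_a$ and $\theta_{a+w}$ which maps $S_0$ to $S_j$. Let $X$ be the sum of the $A=(L/K)^{d-1}$ translates of $F$ by $\Gamma$ on the torus. Define
\[
q_L(t)=\frac1{2MA}\log\E_L\exp\Big(t\sum_{j}\Theta_jX\Big).
\]
By \eqref{eq:torusRP} the chessboard estimate applies (see the Appendix). For each $J\subset\Z/2M\Z$ it gives
\begin{equation}\label{eq:chess}
\log\E_L\exp\Big(t\sum_{j\in J}\Theta_jX\Big)\le|J|\,A\,q_L(t).
\end{equation}

We take for $J$ the multiples of $2K$. For these $\Theta_j$ is a translation by an element of $K\Z^d$. The sum in \eqref{eq:chess} then consists of $|J|A$ translates of $F$ by elements of $K\Z^d$, and $|J|A$ is a fixed positive multiple of $L^d$.

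Choose a parallelepiped $D\subset\Z^d$ which embeds in $\mathbb T_L$ together with its neighborhood, and which misses only $O(L^{d-1})$ of the torus' sites. Both $\mu$ and the torus measure satisfy the DLR equations in $D$. Hence their marginals on $D$ have densities whose ratio lies between $e^{-CL^{d-1}}$ and $e^{CL^{d-1}}$. All but $O(L^{d-1})$ of the above translates of $F$ are supported in $D$, and under $\mu$ each has mean $\mu(F)$. By Jensen's inequality for $\mu$, when $0<t\le1$ the left side of \eqref{eq:chess} is at least $t|J|A\,\mu(F)-CL^{d-1}$. Therefore
\begin{equation}\label{eq:qL}
q_L(t)\ge t\,\mu(F)-C/L\qquad(0<t\le1),
\end{equation}
with $C$ independent of $L$ and $t$.

Let $\nu_L$ be the torus measure tilted by $\exp(t\sum_j\Theta_jX)$, at $t=L^{-1/2}$. It is invariant under $\Gamma$, $\theta_a$ and $\theta_{a+w}$. It satisfies \eqref{eq:torusRP}, since the tilt is the product of an observable of one half with its reflection. By these symmetries, the convexity of $q_L$, and \eqref{eq:qL},
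\[
\nu_L(F)=q_L'(t)\ge q_L(t)/t\ge\mu(F)-CL^{-1/2}.
\]
The tilt is a perturbation of $H$ of fixed range whose strength tends to zero. So any subsequential limit $\nu$ of $\nu_L$ satisfies the DLR equations of $H$. It belongs to $\mathcal K$, and $\nu(F)\ge\mu(F)$.
\end{proof}

\subsection{Two layers determine a Gibbs state}

In the direction of a coordinate axis the DLR equations have a unique continuation property.

\begin{lemma}\label{lem:unique}
Let $a\in\Z$. If two Gibbs states agree on $\A(\{a\le x_1\le a+1\})$, then they are equal.
\end{lemma}

\begin{proof}
Let $\delta$ be the difference of the two states. Suppose that it vanishes on $\A(S)$, where $S=\{b'\le x_1\le b\}$ with integers $b'<b$. We show that it vanishes on $\A(\{b'\le x_1\le b+1\})$. The same argument applies at the other face of $S$, and the lemma then follows by induction. By gauge averaging, $\delta$ vanishes on all continuous local functions of the variables in $S$.

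Let $\Lambda$ be a finite set of sites and edges in the hyperplane $\{x_1=b\}$. Denote by $\xi=(U_{xy},\varphi_x)$ the collection of the variables in $\Lambda$, and by $\omega$ the remaining ones. The variable $\xi$ ranges over a compact subset $\mathcal X$ of a Euclidean space. Parallel transport from the next layer defines $\eta(\omega)=(W_{xy},\psi_x)\in\mathcal X$, with
\[
W_{xy}=U_{x,x+e_1}U_{x+e_1,y+e_1}U_{y+e_1,y},\qquad\psi_x=U_{x,x+e_1}\varphi_{x+e_1}.
\]
The terms of $-H$ which involve $\xi$ add up to $\xi\bullet\eta+V(\xi,\omega)$. Here
\[
\xi\bullet\eta=\beta\sum\re\tr(U_{xy}W_{xy}^*)+\kappa\sum\re(\varphi_x^*\psi_x)
\]
is a real inner product, and $V$ depends only on variables in $\{b-1\le x_1\le b\}\subset S$.

By the DLR equation in $\Lambda$ there is a finite signed measure $\tilde\delta(d\omega)$ such that for all continuous $f$
\begin{equation}\label{eq:DLR}
\delta(f)=\int\tilde\delta(d\omega)\int_{\mathcal X}d\xi\ f(\xi,\omega)\,e^{\xi\bullet\eta(\omega)+V(\xi,\omega)} .
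\end{equation}

Let $h(\omega)$ be a continuous local function of the variables in $S\setminus\Lambda$. Let $m_h$ be the image of $h\,\tilde\delta$ under the map $\eta$, which is a signed measure on $\mathcal X$. For any continuous $g$, the function $f=g(\xi)h(\omega)e^{-V}$ depends only on variables in $S$. So $\delta(f)=0$. Since $d\xi$ has full support, \eqref{eq:DLR} yields
\[
\int e^{\xi\bullet\eta}\,m_h(d\eta)=0\qquad\text{for all }\xi\in\mathcal X .
\]
Integrating this against $m_h(d\xi)$ one gets
\[
\sum_{n\ge0}\frac1{n!}\Big\|\int\eta^{\otimes n}\,m_h(d\eta)\Big\|^2=0 .
\]
Thus all the moments of $m_h$ vanish, and $m_h=0$. By the Stone--Weierstrass theorem, $\tilde\delta$ annihilates every continuous function of $\eta$ and of finitely many variables in $S\setminus\Lambda$.

Now let $F\in\A(\{b'\le x_1\le b+1\})$. Apply the gauge transformation with $g_{x+e_1}=U_{x,x+e_1}$ for $x_1=b$, and $g=1$ elsewhere. It turns the variables on the edges $(x,x+e_1)$ into $1$, and those of the layer $\{x_1=b+1\}$ into $W$ and $\psi$. So for $\Lambda$ large enough, $F$ is a continuous function of $\eta$ and of the variables in $S$. For $f=F$ the inner integral in \eqref{eq:DLR} is then of the kind which $\tilde\delta$ annihilates. Hence $\delta(F)=0$.
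\end{proof}

\subsection{Symmetry of the periodic states}

\begin{proof}[Proof of Theorem~\ref{thm:RP}]
Let $\mu$ be a periodic Gibbs state.

Consider first a site or a mid-edge mirror, and apply Lemma~\ref{lem:fold} with $w=2$. The slab contains two consecutive layers, so $\nu=\mu$ by Lemma~\ref{lem:unique}. Thus $\mu$ is reflection positive in all these mirrors. The reflections in $\{x_i=0\}$ and $\{x_i=\frac12\}$ compose to a unit shift. We conclude that \emph{every} periodic Gibbs state is translation invariant.

Consider next a diagonal mirror $\{\ell=a\}$. For each $w$ let $\nu_w$ be the state provided by Lemma~\ref{lem:fold}. It is a periodic Gibbs state, and hence translation invariant. So is $\mu$. The two therefore agree on each observable which has a translate in $\A(\{a\le\ell\le a+w\})$. Any given observable has this property once $w$ is large. It follows that for every observable $G$, every $F\in\A(\{\ell\ge a\})$, and $w$ large enough,
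\[
\mu(\theta_aG)=\nu_w(\theta_aG)=\nu_w(G)=\mu(G),\qquad\mu(F\,\theta_aF)=\nu_w(F\,\theta_aF)\ge0 .
\]

Finally, the reflections in the mirrors generate the automorphism group of the lattice.
\end{proof}

\section{Emergence of a light cone}\label{sec:cone}

From here on $\langle\,\cdot\,\rangle$ is a periodic Gibbs state. In this section and the next we use only the conclusion of Theorem~\ref{thm:RP}.

\subsection{Transfer operators}

We recall the Osterwalder--Schrader construction~\cite{OS73,OS78}. Let $\theta$ be the reflection in $\{\n\cdot x=0\}$. On the complexification of $\A(\{\n\cdot x\ge0\})$ the form
\[
(F,G)=\langle\overline{\theta F}\,G\rangle
\]
is non-negative. It defines a Hilbert space $\mathcal H_\n$, whose norm satisfies $\|F\|\le\|F\|_2$.

The shifts $\tau_v$ with $v\perp\n$ act on $\mathcal H_\n$ as unitary operators $V_v$. The shift $\tau_\n$ acts as a symmetric operator $T$ which commutes with them. By the iterated Schwarz inequality
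\[
\|TF\|\le\|F\|^{1-2^{-j}}\,\|T^{2^j}F\|^{2^{-j}}\le\|F\|^{1-2^{-j}}\,\|F\|_2^{2^{-j}}
\]
for all $j$, and so $\|T\|\le1$. Positivity in the mirror $\{\n\cdot x=\frac12\n\cdot\n\}$ shows that $T\ge0$.

In particular, let $G\in\A(\{\n\cdot x\le0\})$, $F\in\A(\{\n\cdot x\ge0\})$, and $v\perp\n$. Then for every polynomial $Q$
\begin{equation}\label{eq:poly}
\big|\langle G\ Q(\tau_\n)\tau_vF\rangle\big|=\big|(\theta G,Q(T)V_vF)\big|\le\max_{[0,1]}|Q|\ \|F\|_2\|G\|_2 .
\end{equation}

For $\n=e_1$ we write $x=(t,y)\in\Z\times\Z^{d-1}$. The joint spectrum of $T$ and the $V_y$ is parametrized by $(\lambda,k)\in[0,1]\times(-\pi,\pi]^{d-1}$, so that $T^tV_y$ corresponds to $\lambda^te^{ik\cdot y}$.

\subsection{The spectrum condition}

The next lemma bounds the energy $-\log\lambda$ from below by a multiple of the momentum. It is the only place where the diagonal mirrors are used. Set $c_0=1/55$.

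\begin{lemma}\label{lem:cone}
In $\mathcal H_{e_1}$ the joint spectrum is contained in the set $\{\lambda\le e^{-c_0|k|}\}$. The same holds for the other coordinate directions.
\end{lemma}

\begin{proof}
Fix $j\ge2$. Let $F\in\A(\{x_1\ge|x_j|\})$, and let $\rho$ be its spectral measure in $\mathcal H_{e_1}$. Let $\theta$ be the reflection in $\{x_1=0\}$. Each of the two diagonal mirrors $\{x_1\pm x_j=0\}$ separates $F$ from $\theta F$.

For integers $h,m\ge1$ put $A=\tau_{h(e_1+e_j)}$ and $B=\tau_{h(e_1-e_j)}$. Consider
\begin{equation}\label{eq:Im}
\begin{split}
I_m&=\big\langle\theta F\ (AB)^{8m}(2-A-B)^{2m}F\big\rangle\\
&=\int\Big[\lambda^{8h}\big(2-2\lambda^h\cos hk_j\big)\Big]^{2m}\,d\rho .
\end{split}
\end{equation}
We estimate the first expression through the expansion
\[
(2-A-B)^{2m}=\sum_{i=0}^{2m}\binom{2m}{i}(1-A)^i(1-B)^{2m-i}.
\]

For a term with $i\ge m$ we use \eqref{eq:poly} with $\n=e_1+e_j$. The factor $A^{8m}(1-A)^i$ contributes at most
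\[
\max_{u\in[0,1]}\big(u^8(1-u)\big)^m\le9^{-m}.
\]
The factor $B^{8m}(1-B)^{2m-i}$ is a combination of shifts parallel to this mirror. The absolute values of its coefficients add up to $2^{2m-i}\le2^m$. For $i<m$ we argue in the same way with $\n=e_1-e_j$. Altogether
\[
I_m\le4^m\,2^m\,9^{-m}\,\|F\|_2^2\le\|F\|_2^2 .
\]

Letting $m\to\infty$ in \eqref{eq:Im}, we find that $\rho$-almost everywhere
\[
\lambda^{8h}\big(2-2\lambda^h\cos hk_j\big)\le1\qquad\text{for all }h\ge1 .
\]
If $k_j\ne0$, take $h=\lceil\pi/(2|k_j|)\rceil$. Then $\pi/2\le h|k_j|\le3\pi/2$, so that $\cos hk_j\le0$ and $\lambda^{8h}\le1/2$. Hence
\[
-\log\lambda\ \ge\ \frac{\log2}{12\pi}\,|k_j|\ \ge\ c_0|k_j| .
\]

A general $F\in\A(\{x_1\ge0\})$ is moved into the wedge $\{x_1\ge|x_j|\}$ by some power $T^n$. That multiplies its spectral measure by $\lambda^{2n}$, and at $\lambda=0$ there is nothing to prove. Such vectors span a dense subspace, and $j$ was arbitrary.
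\end{proof}

It follows that correlations vary slowly on the scale of the separation.

\begin{lemma}\label{lem:smooth}
Let $F,G\in\A([-r,r]^d)$, $R=2r$, and $D=2-\tau_{Re_1}-\tau_{-Re_1}$. If $x=(t,y)$ with $|y|\ge2R$, then for each $m\ge1$
\[
\big|\langle G\ D^m\tau_xF\rangle\big|\le C_m\big(R/|y|\big)^{2m}\,\|F\|_2\|G\|_2 ,
\]
where $C_m$ depends only on $m$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $x_2=|y|$. The expectation is a matrix element in $\mathcal H_{e_2}$, between the reflection of $\tau_{-re_2}G$ and $\tau_{re_2}F$. The operator is the product of a unitary one with
\[
T^{|y|-R}\,(2-V_{Re_1}-V_{-Re_1})^m .
\]
By Lemma~\ref{lem:cone} its norm is at most $\sup_{u\ge0}e^{-c_0u|y|/2}(Ru)^{2m}$.
\end{proof}

\section{Proof of the clustering bound}\label{sec:cluster}

In this section $\theta$ is the reflection in $\{x_1=0\}$, $R=2r$, and $C$ denotes constants which depend only on $d$. For $F\in\A([-r,r]^d)$ let $\rho_F$ be the spectral measure of the vector $\tau_{re_1}F$ in $\mathcal H_{e_1}$. Then, for $t\ge R$,
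\begin{equation}\label{eq:spec}
\begin{split}
\langle\theta F\ \tau_{(t,y)}F\rangle&=\int\lambda^{t-R}e^{ik\cdot y}\,d\rho_F,\\
\langle\theta F\ \tau_{(-t,y)}F\rangle&=\int\lambda^{t-R}e^{ik\cdot y}\,d\rho_{\theta F}.
\end{split}
\end{equation}
The second line follows from the first by the invariance of the state under $\theta$.

\subsection{A sum rule}

For a quantum system with a local Hamiltonian, the first moment of the energy at given momentum is bounded by a double commutator. Our transfer operator comes with no such local structure. The following bound takes its place.

\begin{lemma}\label{lem:sum}
For every $F\in\A([-r,r]^d)$ and every measurable $g\ge0$,
\begin{equation}\label{eq:sum}
\int g(k)\,(1-\lambda^R)\,d\rho_F\ \le\ C\,R^{d-1}\,\|F\|_2^2\int_{(-\pi,\pi]^{d-1}}g(k)\,dk .
\end{equation}
\end{lemma}

\begin{proof}
We construct a difference operator in $t$ of high order, which samples only the times $|t|\ge R$ covered by \eqref{eq:spec}. Let $H_i=1+\frac12+\dots+\frac1i$, and
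\[
q(z)=\sum_{i=1}^{2d-1}H_i\,(1-z)^i,\qquad\Psi(z)=z\,q(z)+z^{-1}q(z^{-1}).
\]
Clearly $q(u)\ge1-u$ on $[0,1]$.

The polynomial $q$ is the Taylor polynomial of $-z^{-1}\log z$ at $z=1$. Hence $zq(z)=-\log z+O((z-1)^{2d})$. The logarithms cancel in $\Psi$, which therefore has a zero of order at least $2d$ at $z=1$. Consequently
\begin{equation}\label{eq:factor}
\Psi(z)=(2-z-z^{-1})^d\,\Psi_0(z)
\end{equation}
for a Laurent polynomial $\Psi_0$ which depends only on $d$.

For $y\in\Z^{d-1}$ define
\[
f(y)=\big\langle\theta F\ \Psi(\tau_{Re_1})\,\tau_{(0,y)}F\big\rangle .
\]
The polynomial $zq(z)$ contains only strictly positive powers of $z$. So \eqref{eq:spec} applies to each term, and gives
\begin{equation}\label{eq:f}
f(y)=\int q(\lambda^R)\,e^{ik\cdot y}\,d(\rho_F+\rho_{\theta F}).
\end{equation}

On the other hand $|f(y)|\le C\|F\|_2^2$ for all $y$, by the Schwarz inequality. For $|y|\ge2R$, \eqref{eq:factor} and Lemma~\ref{lem:smooth} give $|f(y)|\le C(R/|y|)^{2d}\|F\|_2^2$. Thus
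\[
\sum_y|f(y)|\le C\,R^{d-1}\|F\|_2^2 .
\]

By \eqref{eq:f}, the $f(y)$ are the Fourier coefficients of the $k$-marginal of the positive measure $q(\lambda^R)\,d(\rho_F+\rho_{\theta F})$. That marginal therefore has a density bounded by $CR^{d-1}\|F\|_2^2$. Since $q(\lambda^R)\ge1-\lambda^R$, the claim follows.
\end{proof}

\subsection{The power law}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\langle F\rangle=\langle G\rangle=0$. For $|x|<2R$ the claim follows from the Schwarz inequality. By symmetry it remains to consider $x=(t,y)$ with $t=|x|\ge2R$.

First we check that $\rho_F(\{\lambda=1\})=0$. By Lemma~\ref{lem:cone}, $\lambda=1$ forces $k=0$. The mass of the point $(1,0)$ is the limit of the averages of the first line of \eqref{eq:spec} over large cubes. By ergodicity this limit is $\langle\theta F\rangle\langle F\rangle=0$.

Let $n=t-R$, so that $n\ge R$ and $n\ge|x|/2$. The function $\lambda^n/(1-\lambda^R)$ is increasing on $[0,1)$. Thus, by Lemma~\ref{lem:cone}, $\rho_F$-almost everywhere
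\[
\lambda^n\le g(k)\,(1-\lambda^R),\qquad g(k)=\frac{e^{-c_0n|k|}}{1-e^{-c_0R|k|}}\le e^{-c_0n|k|}\Big(1+\frac1{c_0R|k|}\Big),
\]
with $g(0)=\infty$. Since $d-1\ge2$, the singularity is integrable, and
\[
\int g(k)\,dk\le C\big(n^{1-d}+R^{-1}n^{2-d}\big).
\]
Lemma~\ref{lem:sum} now yields
\begin{equation}\label{eq:final}
\int\lambda^n\,d\rho_F\le C\,(R/n)^{d-2}\,\|F\|_2^2 .
\end{equation}

The same bound holds for $\theta G$. Finally,
\[
\begin{split}
\big|\langle G\,\tau_xF\rangle\big|&=\big|\big(\tau_{re_1}\theta G,\ T^nV_y\,\tau_{re_1}F\big)\big|\\
&\le\Big(\int\lambda^n\,d\rho_{\theta G}\Big)^{1/2}\Big(\int\lambda^n\,d\rho_F\Big)^{1/2},
\end{split}
\]
and \eqref{eq:main} follows from \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
1) By Theorem~\ref{thm:RP} the state is translation invariant, and so it is a mixture of pure phases. Average \eqref{eq:main} over the mixture and apply the Schwarz inequality. The limit is the average of $\langle F\rangle\langle G\rangle$ over the pure phases.

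2) The limit is a translation invariant Gibbs state. It satisfies \eqref{eq:main}, because $C_d$ does not depend on the couplings. Two local functions with distant supports can be gauge averaged separately. So the state is mixing, and hence ergodic.
\end{proof}

\section{The action density at almost every coupling}\label{sec:ae}

For the action density, the sum rule can be replaced by a thermodynamic bound on the fluctuations.

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
For a rectangular box $B$ with corners in $\Z^d$, let $S_B$ be the sum of the translates of $s$ over the unit cubes of $B$. If $\theta$ is the reflection in a face of $B$, then $S_B+\theta S_B=S_{B\cup\theta B}$. Reflection positivity thus gives
\[
\langle e^{tS_B}\rangle^2\le\langle e^{tS_{B\cup\theta B}}\rangle .
\]
Write $S_n$ for $S_{[0,n]^d}$, and apply this repeatedly in all directions. One obtains
\[
\log\langle e^{tS_n}\rangle\le\lim_{j\to\infty}2^{-jd}\log\langle e^{tS_{2^jn}}\rangle=n^d\big[P(\beta+t)-P(\beta)\big].
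\]
The equality holds in any Gibbs state, by the DLR equations and since each plaquette lies in $2^{d-2}$ unit cubes. Adding the bounds for $t$ and $-t$ and letting $t\to0$ we get
\begin{equation}\label{eq:var}
\langle S_n;S_n\rangle\le\chi(\beta)\,n^d .
\end{equation}

Let $\rho$ be the spectral measure of $s-\langle s\rangle$ in $\mathcal H_{e_1}$. Since $\|\cdot\|\le\|\cdot\|_2$, \eqref{eq:var} implies
\[
\int\Big|\sum_{u=0}^{n-1}\lambda^u\Big|^2\ \prod_{j=2}^d\Big|\sum_{u=0}^{n-1}e^{ik_ju}\Big|^2\,d\rho\le\chi(\beta)\,n^d .
\]
Where $\lambda\ge e^{-c_0/n}$, Lemma~\ref{lem:cone} gives $|k|\le1/n$, and each of the $d$ sums has modulus at least $n/2$. Hence
\[
\rho\big(\{\lambda\ge e^{-c_0/n}\}\big)\le4^d\,\chi(\beta)\,n^{-d}\qquad(n\ge1).
\]
The total mass of $\rho$ is at most $\chi(\beta)$, by \eqref{eq:var} with $n=1$. Therefore $\rho(\{\lambda\ge e^{-E}\})\le C\chi(\beta)E^d$ for all $E>0$, and so
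\[
\int\lambda^n\,d\rho\le C\,\chi(\beta)\,(n+1)^{-d}\qquad(n\ge0).
\]

By symmetry we may take $x_1=|x|$. The reflection of $s$ in $\{x_1=0\}$ is $\tau_{-e_1}s$. Thus $|\langle s;\tau_xs\rangle|\le\int\lambda^{x_1-1}d\rho$, which proves \eqref{eq:ae}.
\end{proof}

We close with three remarks.

1) The diagonal mirrors are indispensable. A stack of independent critical planar Ising models is ergodic, and is reflection positive in all the site and mid-edge mirrors of $\Z^3$. Yet within a layer its correlations decay only as $|x|^{-1/4}$.

2) The bound \eqref{eq:main} involves only the ratio $r/|x|$. It is therefore not weakened when the lattice spacing is sent to zero along any sequence of couplings. This is not the case for estimates of infrared type, whose constants refer to the lattice scale.

3) Nothing in the argument distinguishes $SU(N)$ from $U(1)$, or from a spin system with Goldstone modes. A proof of exponential decay for non-abelian groups will require an input which does.

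\appendix

\section{The chessboard estimate}

For completeness we derive \eqref{eq:chess} by the argument of~\cite{FILS78}, which applies to all three kinds of mirrors. For $J\subset\Z/2M\Z$ let
\[
\mathcal R(J)=e^{-|J|Aq_L(t)}\ \E_L\prod_{j\in J}e^{t\Theta_jX}.
\]
Then $\mathcal R$ equals $1$ at the empty set and at the full set. We need to show that $\mathcal R\le1$.

Each pair of opposite mirrors between slabs cuts $\Z/2M\Z$ into two arcs. Let $J^+$ and $J^-$ be the sets obtained from $J$ by keeping its part in one arc and reflecting that part onto the other. By \eqref{eq:torusRP} and the Schwarz inequality,
\[
\mathcal R(J)^2\le\mathcal R(J^+)\,\mathcal R(J^-).
\]
So if $J$ maximizes $\mathcal R$, then so do $J^+$ and $J^-$.

Call a \emph{run} a sequence of consecutive indices which are all in $J$ or all outside $J$. If a maximizer has a run of length $i$, then reflecting at an end of that run produces a maximizer with a run of length at least $\min(2i,2M)$. After finitely many steps one arrives at the empty or the full set. The maximum of $\mathcal R$ is therefore $1$.

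\begin{thebibliography}{99}

\bibitem{AC25} A. Adhikari and S. Cao, Correlation decay for finite lattice gauge theories at weak coupling. \emph{Ann. Probab.} 53 (2025).

\bibitem{Aiz25} M. Aizenman, Geometric analysis of Ising models, part III. arXiv:2509.02850.

\bibitem{AD21} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).

\bibitem{AHR62} H. Araki, K. Hepp and D. Ruelle, On the asymptotic behaviour of Wightman functions in space-like directions. \emph{Helv. Phys. Acta} 35 (1962).

\bibitem{Bei75} H. van Beijeren, Interface sharpness in the Ising system. \emph{Comm. Math. Phys.} 40 (1975).

\bibitem{BK06} M. Biskup and R. Koteck\'y, Forbidden gap argument for phase transitions proved by means of chessboard estimates. \emph{Comm. Math. Phys.} 264 (2006).

\bibitem{BS83} C. Borgs and E. Seiler, Lattice Yang--Mills theory at nonzero temperature and the confinement problem. \emph{Comm. Math. Phys.} 91 (1983).

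\bibitem{Cha19} S. Chatterjee, Yang--Mills for probabilists. In \emph{Probability and Analysis in Interacting Physical Systems}, Springer (2019).

\bibitem{Dob72} R. L. Dobrushin, Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).

\bibitem{DS26} P. Duncan and B. Schweinhart, A topological formula for Potts lattice gauge theory correlations. arXiv:2607.02434.

\bibitem{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62 (1978).

\bibitem{FSS76} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).

\bibitem{FS82} J. Fr\"ohlich and T. Spencer, Massless phases and symmetry restoration in abelian gauge theories and spin systems. \emph{Comm. Math. Phys.} 83 (1982).

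\bibitem{Geo11} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., De Gruyter (2011).

\bibitem{JL26} J. Jiang and S. Lang, No roughening transition for the Ising model on $\Z^d$ with $d\ge4$. arXiv:2611.27805.

\bibitem{Mer67} N. D. Mermin, Absence of ordering in certain classical systems. \emph{J. Math. Phys.} 8 (1967).

\bibitem{MM77} A. Messager and S. Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).

\bibitem{OS73} K. Osterwalder and R. Schrader, Axioms for Euclidean Green's functions. \emph{Comm. Math. Phys.} 31 (1973).

\bibitem{OS78} K. Osterwalder and E. Seiler, Gauge field theories on a lattice. \emph{Ann. Physics} 110 (1978).

\bibitem{Sch77} R. Schrader, New correlation inequalities for the Ising model and $P(\phi)$ theories. \emph{Phys. Rev. B} 15 (1977).

\bibitem{SZZ23} H. Shen, R. Zhu and X. Zhu, A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400 (2023).

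\bibitem{Sok82} A. D. Sokal, An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$. \emph{Ann. Inst. H. Poincar\'e A} 37 (1982).

\bibitem{Weg71} F. J. Wegner, Duality in generalized Ising models and phase transitions without local order parameters. \emph{J. Math. Phys.} 12 (1971).

\bibitem{Wil74} K. G. Wilson, Confinement of quarks. \emph{Phys. Rev. D} 10 (1974).

\end{thebibliography}

\end{document}
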